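\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand\O{\mathcal O}
\newcommand\C{\mathbb C}\newcommand\Z{\mathbb Z}\newcommand\Q{\mathbb Q}
\newcommand\PP{\mathbb P}\newcommand\EE{\mathbb E}\newcommand\KK{\mathbb K}
\newcommand\cS{\mathcal S}\newcommand\cD{\mathcal D}\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}\newcommand\cI{\mathcal I}\newcommand\cJ{\mathcal J}
\newcommand\cN{\mathcal N}\newcommand\cT{\mathcal T}
\newcommand\sZ{\mathsf Z}\newcommand\bZ{\mathbf Z}\newcommand\sX{\mathsf X}
\newcommand\sx{\mathsf x}\newcommand\se{\mathsf e}\newcommand\sN{\mathsf N}
\newcommand\sG{\mathsf G}\newcommand\sS{\mathsf S}\newcommand\sT{\mathsf T}
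\newcommand\bp{\mathbf p}\newcommand\bt{\mathbf t}\newcommand\CO{\mathsf{CO}}
\newcommand\vir{\mathrm{vir}}\newcommand\vd{\mathrm{vd}}\newcommand\pt{\mathrm{pt}}
\newcommand\SW{\mathrm{SW}}\newcommand\SU{\mathrm{SU}}
\newcommand\hor{\mathrm{hor}}\newcommand\ver{\mathrm{ver}}
\DeclareMathOperator\RHom{RHom}\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hilb{Hilb}\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Res{Res}\DeclareMathOperator\eu{eu}
\DeclareMathOperator\ch{ch}\DeclareMathOperator\rk{rk}

\begin{document}

\title[Vafa-Witten invariants with a surface operator]{$S$-duality for Vafa-Witten invariants with a surface operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a smooth projective surface with $H_1(S,\Z)=0$ and $p_g(S)>0$, and let $D\subset S$ be any smooth connected curve. We determine the refined $\SU(2)$ Vafa-Witten partition function of $S$ with a surface operator along $D$, in odd degree. This is the generating series of K-theoretic invariants of rank 2 parabolic Higgs sheaves.

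We compute both the horizontal and the vertical contribution, to all orders, in terms of Seiberg-Witten invariants and theta functions. We then show that the resulting formula satisfies $S$-duality, as predicted by Gukov-Witten.

The proof combines Hecke correspondences on $S$, a residue formula for Quot schemes on $D$, and blow-up equations for parabolic sheaves.
\end{abstract}
\maketitle

\section{Introduction}

The $S$-duality conjecture of Vafa-Witten \cite{VW} predicts that generating series of instanton counts on a 4-manifold are modular, with $\tau\mapsto-1/\tau$ exchanging the gauge group and its Langlands dual. On a projective surface the counts are the invariants of Higgs sheaves constructed by Tanaka-Thomas \cite{TT} and refined by Thomas \cite{Tho}. In rank 2 they have a \emph{horizontal} part, which is the virtual $\chi_y$-genus of a moduli space of stable sheaves, and a \emph{vertical} part, which comes from nested Hilbert schemes. For $p_g>0$, closed formulas were conjectured in \cite{VW,DPS,GK}. Arbesfeld-Kool-Laarakker \cite{AKL} proved the vertical one.

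Gukov-Witten \cite{GW} extended $S$-duality to gauge theory with a \emph{surface operator}, that is, a prescribed singularity along a real surface. In algebraic geometry this is a parabolic structure along a curve $D$. A new variable records the degree of the flag, and the duality predicts that it transforms as the elliptic variable of a Jacobi form. Kapranov \cite{Kap} found such behaviour in motivic counts of bundles along a curve of negative self-intersection. The local theory on $\C^2$ is studied in \cite{ABD}, and the analogue in Donaldson theory in \cite{KM,Tan}. Jiang-Kundu \cite{JK} defined the Vafa-Witten invariants using root stacks, calculated some vertical terms on a quintic, and raised the problem of $S$-duality.

In this paper we calculate the whole rank 2 partition function, for every such curve $D$.

\subsection{Parabolic Higgs sheaves}

Let $(S,H)$ be a smooth polarized complex surface with $H_1(S,\Z)=0$ and $p_g(S)>0$. We write $K=K_S$ and $\chi=\chi(\O_S)$. Let $D\subset S$ be a smooth connected curve of genus $g$. Denote by $\cS\to S$ the square root stack along $D$ and by $\cD$ its reduced divisor over $D$. Then $K_{\cS}=K+\cD$.

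A torsion free sheaf $\cE$ on $\cS$ is the same as a chain $E(-D)\subset E'\subset E$ of torsion free sheaves on $S$. Here $E$ and $E'$ are the direct images of $\cE$ and $\cE(-\cD)$. Put
\[
L=E'/E(-D),\qquad N=E/E'.
\]
We call $\cE$ a \emph{parabolic sheaf} if $\rk E=2$ and $L,N$ have rank 1 on $D$. Its invariants are
\[
c_1=c_1(E),\qquad \Delta=c_2(E)-\tfrac14c_1^2,\qquad \ell=\deg N-\deg L .
\]
A trace-free Higgs field $\phi\colon\cE\to\cE\otimes K_{\cS}$ induces a map $E\to E(K+D)$. We assume that $c_1H$ is odd, and call $(\cE,\phi)$ stable if $(E,\phi)$ is slope stable. This is parabolic stability for a small weight.

The moduli space $\cN=\cN(c_1,\Delta,\ell)$ of stable pairs has a symmetric obstruction theory, and the $\C^*$-action scaling $\phi$ has projective fixed locus \cite{JK}. If $y$ is the weight of this action, then
\[
T^{\vir}_{\cN}=T-yT^\vee,\qquad T=-\RHom_{\cS}(\cE,\cE)_0,\qquad \vd:=\rk T .
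\]
The invariant $\chi(\cN,\widehat\O^{\vir})$ is defined by localization, as in \cite{Tho}. We consider
\begin{align*}
\sZ_{S,D,c_1}&=\sum_{\Delta,\ell}\mathsf m(\Delta,\ell)\,(-1)^{\vd}\chi(\cN,\widehat\O^{\vir}),\\
\mathsf m(\Delta,\ell)&=q^{\Delta-\chi+\frac{K^2}{12}+\frac{g-1}6}\,z^{\frac\ell2+1-g}.
\end{align*}
This is a series in $q$ over the field $\KK=\Q(y^{1/2})(\!(z^{1/2})\!)$. We write $\sZ=\sZ^{\hor}+\sZ^{\ver}$ for the contributions of the fixed points with $\phi=0$ and $\phi\ne0$.

\subsection{The partition function}

Let $q=e^{2\pi i\tau}$, $y=e^{2\pi i\mu}$, $z=e^{2\pi i\zeta}$, and let $\eta$ be the Dedekind eta function. For $\epsilon\in\Z/2$, define
\begin{gather*}
\Theta_\epsilon(z)=\sum_{n\in\Z+\epsilon/2}q^{n^2}z^n,\qquad
\vartheta(z)=q^{\frac1{12}}(z^{\frac12}-z^{-\frac12})\prod_{n\ge1}(1-zq^n)(1-z^{-1}q^n),\\
\varphi(\tau,\mu)=\frac1{\eta^{10}\vartheta(y)},\qquad
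R=\frac{\vartheta(y^2)}{\vartheta(y)\vartheta(zy)\vartheta(z/y)},\qquad \kappa=y^{\frac12}-y^{-\frac12}.
\end{gather*}
For $a\in H^2(S,\Z)$, let $\SW(a)$ be the degree of the virtual class of the linear system $|a|$. This class vanishes unless $a^2=aK$, and $\SW(K-a)=(-1)^\chi\SW(a)$ \cite[Section 6.3]{Moc}.

For two vectors $u=(u_0,u_1)$ and $v=(v_0,v_1)$, set
\begin{equation}\label{Psi}
\Psi_a(u,v)=\eta^{2K^2}\,\frac{u_0^{(K-a)D}\,u_1^{aD}}{v_0^{(K-a)(K+D)}\,v_1^{a(K+D)}}
\left(\frac{v_0^4-v_1^4}{R\,(u_0^2v_0^2-u_1^2v_1^2)}\right)^{g-1}.
\end{equation}
Let $\sigma u=(u_1,u_0)$ and $u^{(\lambda)}=\frac12(u_0+\lambda u_1,\,u_0-\lambda u_1)$. For $c\in H^2(S,\Z/2)$, put
\[
V_c(u,v)=\sum_{\nu=0,1}\ \sum_{a\equiv c+\nu D}\SW(a)\,\Psi_a(\sigma^\nu u,v),\qquad
\widehat V_c=\sum_{c'\in H^2(S,\Z/2)}(-1)^{cc'}V_{c'} .
\]
Finally, take $u=(\Theta_0(z),\Theta_1(z))$ and $v=(\Theta_0(y),\Theta_1(y))$, and define
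\begin{equation}\label{formula}
\begin{split}
\bZ_c(\tau,\mu,\zeta)={}&\big(-\varphi(2\tau,2\mu)\big)^\chi\,V_c(u,v)
+2\big(\tfrac12\varphi(\tfrac\tau2,\mu)\big)^\chi\,\widehat V_c(u^{(1)},v^{(1)})\\
&+2i^{c^2}\big(\tfrac12\varphi(\tfrac{\tau+1}2,\mu)\big)^\chi\,\widehat V_c(u^{(i)},v^{(i)}).
\end{split}
\end{equation}

\begin{theorem}\label{main}
For all $S,H,D$ as above and every algebraic class $c_1$ with $c_1H$ odd,
\[
\sZ_{S,D,c_1}=\kappa^\chi\,\bZ_{c_1}.
\]
The first term of \eqref{formula} is the vertical contribution. The other two terms give the virtual $\chi_y$-genera of the moduli spaces of stable parabolic sheaves.
\end{theorem}

\subsection{$S$-duality}

The partition function of the dual group $\mathrm{SO}(3)$ is the Fourier transform of $\bZ_c$ with respect to the flux $c$.

\begin{theorem}\label{sdual}
Let $Q=(D^2+2KD)\zeta^2-(4\chi+K^2+KD)\mu^2$. Then
\[
\bZ_c\Big(-\frac1\tau,\frac\mu\tau,\frac\zeta\tau\Big)
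=(-1)^{g-1}\,2^{-\frac{b_2(S)}2}\,\tau^{-5\chi}\Big(\frac\tau i\Big)^{\frac{K^2}2}e^{\frac{\pi iQ}{2\tau}}
\sum_{c'}(-1)^{cc'}\,\bZ_{c'}(\tau,\mu,\zeta).
\]
Moreover, $\bZ_c$ is even in $\zeta$, and
\begin{align*}
\bZ_c(\tau+1,\mu,\zeta)&=i^{-c^2}e^{\pi i(K^2+2g-2)/6}\,\bZ_c(\tau,\mu,\zeta),\\
\bZ_{c+D}(\tau,\mu,\tau-\zeta)&=q^{\frac{D^2}4+1-g}\,z^{2g-2-\frac{D^2}2}\,\bZ_c(\tau,\mu,\zeta).
\end{align*}
\end{theorem}

\begin{remark}
Our results are limited to rank 2 and to the stability condition above. As in \cite{VW,DPS}, the sum in Theorem \ref{sdual} evaluates the closed formula on all fluxes $c'$. We do not identify $\bZ_{c'}$ with a sheaf count when $c'H$ is even, or when $c'$ is not algebraic. The latter case would require twisted sheaves.
\end{remark}

\begin{remark}
We also allow $D=\varnothing$ in the proofs. In that case $\cE$ is an ordinary rank 2 sheaf, $\ell=g-1=0$, and only the terms with $\nu=0$ occur. The argument then gives the formula conjectured in \cite{GK}, for $c_1H$ odd.
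\end{remark}

\subsection{Method}

The main difficulty is the horizontal contribution, because stable sheaves are not parametrized by Hilbert schemes. In Section \ref{sec:hecke} we derive differential equations for descendent integrals from the Hecke correspondences of \cite{EGL,Neg}. They are global versions of Nekrasov's Dyson-Schwinger equations \cite{Nek}. We show that they propagate the exponential shape of Witten's formula for Donaldson invariants, proved in \cite{GNY2}, to other multiplicative insertions. In Section \ref{sec:quot} we show that the surface operator is a sum of two such insertions.

Both contributions are thereby reduced to finitely many universal series. Following the strategy of \cite{AKL}, we determine these by blow-up equations, which we prove in Section \ref{sec:blowup} and solve in Section \ref{sec:solve}. The horizontal and vertical series turn out to satisfy the same equations, written in two different bases of the space of theta functions. Theorem \ref{sdual} is proved in Section \ref{sec:sdual}.

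\section{Preliminaries}

\subsection{Ext groups}
In families, $\RHom$ denotes the relative complex or its K-theory class. For torsion free sheaves $\cE_1,\cE_2$ of any ranks on $\cS$, we have
\begin{equation}\label{ext}
\RHom_{\cS}(\cE_1,\cE_2)=\RHom_S(E_1,E_2)-\RHom_D(L_1,N_2).
\end{equation}
For vector bundles, this holds because a map $E_1\to E_2$ preserves the flags exactly when the induced map $L_1\to N_2$ is zero. The general case follows by taking resolutions.

\subsection{Virtual classes}

\begin{lemma}\label{siebert}
Let $Y_m\to\cdots\to Y_0=\pt$ be morphisms of quasi-projective schemes, each with a relative perfect obstruction theory. The iterated virtual pull-back of $[Y_0]$ depends only on the scheme $Y_m$ and on the sum of the virtual tangent classes in $K^0(Y_m)$.
\end{lemma}
\begin{proof}
For $m=1$ this is Siebert's formula \cite{Sie}. In general, pull back to an affine bundle over $Y_m$ with affine total space. This is injective on Chow groups. On an affine scheme, there are no non-zero maps from a complex of vector bundles in degrees $0,1$ to a complex in degrees $\le-2$. So the connecting map of cotangent complexes lifts to a map between two consecutive obstruction theories. Its cone is an obstruction theory for the composite morphism, and the three form a compatible triple. Functoriality of virtual pull-backs \cite{Man} now reduces us to $m=1$.
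\end{proof}

For a K-theory class $V$ and a variable $h$, put $\eu(Ve^h)=\sum_jc_j(V)h^{\rk V-j}$. We write $\Res_h$ for the coefficient of $h^{-1}$. If $V=[V^0\to V^1]$ is a complex of vector bundles, let $p\colon\PP(V)\to Y$ be the scheme of lines in its kernel. It is a zero locus in $\PP(V^0)$, with relative virtual tangent class $V(1)-\O$. For $h=c_1(\O(1))$, we have
\begin{equation}\label{push}
p_*\big(f(h)\cap p^!\alpha\big)=\Res_h\frac{f(h)}{\eu(Ve^h)}\cap\alpha .
\end{equation}

\subsection{The $\chi_y$-genus}
Put
\[
\sx(w)=\frac{y^{-1/2}-y^{1/2}w^{-1}}{1-w^{-1}} .
\]
For $V$ with Chern roots $r_j$, let $\sx(Vw)=\prod_j\sx(we^{r_j})$ and $\sX(V)=\prod_jr_j\sx(e^{r_j})$. In particular $\sX(\O)=-\kappa$. The symmetrized virtual $\chi_y$-genus is $\widehat\chi_{-y}=\int\sX(T^{\vir})$ \cite{FG}.

By virtual Riemann-Roch, $\chi(\cN,\widehat\O^{\vir})$ is the integral over $[\cN^{\C^*}]^{\vir}$ of a product over the Chern roots $r$ of $T-yT^\vee$. A moving root gives $(e^{r/2}-e^{-r/2})^{-1}$, and a fixed root gives $r(e^{r/2}-e^{-r/2})^{-1}$. Apart from the factors $r$, a root $r$ of $T$ and its partner in $-yT^\vee$ together give $-\sx(e^r)$. Hence
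\begin{equation}\label{hor0}
\sZ^{\hor}_{S,D,c_1}=\sum_{\Delta,\ell}\mathsf m(\Delta,\ell)\int_{[P]^{\vir}}\sX(T),
\end{equation}
where $P=P(c_1,\Delta,\ell)$ is the moduli space of parabolic sheaves with $E$ stable.

\subsection{Local functionals}
Let $X$ be $S$ or $D$. Denote its top Chern class by $\se$ and the class of its diagonal by $\mathsf d$. Then $\mathsf d^2=\mathsf d\,\se$ and $\se^2=0$. Let $F$ be a power series in variables $\mathbf f=(f_k)$, which we evaluate on even classes on $X$ times a parameter space. Given classes $\delta_k$ on a second copy of $X$, put $\partial_\delta=\sum_k\delta_k\,\partial/\partial f_k$. Taylor's formula gives
\begin{equation}\label{shift}
\int_XF(\mathbf f+\mathsf d\,\delta)=\int_XF(\mathbf f)+\Big(\partial_\delta F+\frac{\se}2\partial_\delta^2F\Big)(\mathbf f),
\end{equation}
where the last term lives on the second copy.

We also need the dual statement on $S$. Let $\gamma_\alpha,\gamma^\alpha$ be dual bases of $H^*(S,\Q)$. Put $t_k=\sum_\alpha t_{k,\alpha}\gamma_\alpha$ with formal coefficients, and $\nabla_k=\sum_\alpha\gamma^\alpha\,\partial/\partial t_{k,\alpha}$. Then $\nabla_k\int_SF(\bt)=\partial_kF$ and $\nabla_kF(\bt)=\se\,\partial_kF$. So, for any polynomial $W$,
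\begin{equation}\label{wkb}
\begin{gathered}
W(\nabla)\,e^{\int_SF}=W\langle F\rangle\,e^{\int_SF},\\
W\langle F\rangle:=W(\partial F)+\frac{\se}2\sum_{k,l}(\partial_k\partial_lW)(\partial F)\,\partial_k\partial_lF .
\end{gathered}
\end{equation}
The coefficients of $W$ may depend on $\bt$, provided that they are written to the left of $\nabla$.

\section{Hecke correspondences}\label{sec:hecke}

In this section, we show that multiplicative integrals over moduli spaces of stable sheaves are sums of monomials in universal series.

Let $M_n$ be the moduli space of stable rank 2 sheaves on $S$ with first Chern class $c_1$ and virtual dimension $n=4\Delta-3\chi$. Since $c_1H$ is odd, it is projective and has a universal sheaf $\EE$. In rational cohomology, put
\[
\overline\EE=\EE\otimes(\det\EE)^{-1/2},\qquad p_k=c_k(\overline\EE)\in H^{2k}(M_n\times S),\qquad \bp=(p_2,p_3,\dots).
\]
We give $p_k$ degree $k$, divisor classes degree 1, and $\se$ degree 2. For a series $f(\Lambda)$, let $[f]$ be its part with exponents congruent to $-c_1^2-3\chi$ modulo 4. Put
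\[
\varepsilon_a=2^{2-\chi+K^2}(-1)^{ac_1}\SW(a).
\]
We use the main result of \cite{GNY2}, written for virtual classes with the complex orientation.

\begin{theorem}[G\"ottsche-Nakajima-Yoshioka]\label{gny}
For $\alpha\in H^2(S,\Q)$,
\[
\sum_n\Lambda^n\int_{[M_n]^{\vir}}e^{\int_S(\alpha+x\,\pt)p_2}
=\Big[\sum_a\varepsilon_a\,e^{\Lambda^2(\alpha^2/2+2x)+\Lambda(K-2a)\alpha}\Big].
\]
\end{theorem}

\subsection{Differential equations}
Consider the series
\[
\mathsf D(\bt)=\sum_n\Lambda^n\int_{[M_n]^{\vir}}\exp\Big(\sum_{k\ge2}\int_St_kp_k\Big).
\]
Subtract from $\overline\EE$ a line bundle on the diagonal with first Chern class $w$. By Riemann-Roch, this changes $p_k$ into $p_k+\mathsf d\,\delta_k$, where $\delta_k(w,\bp,K,\se)$ is a universal polynomial of degree $k-2$ and $\delta_2=1$.

\begin{proposition}\label{ward}
For $k\ge3$, we have $\nabla_k\mathsf D=\Lambda^4\,W_k(\bt,\nabla)\mathsf D$, where
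\[
W_k(\bt,\bp)=\Res_w\frac{(-w-K)^{k-3}\exp\big(\sum_lt_l\delta_l\big)}{w^2+p_2-p_3w^{-1}+p_4w^{-2}-\cdots}.
\]
\end{proposition}
\begin{proof}
Let $\mathfrak Z$ parametrize inclusions $E\subset E_-$, where $E\in M_n$, $E_-\in M_{n-4}$, and $E_-/E\cong\C_x$ for some $x\in S$. Such a modification preserves slope stability. Let $\mathcal L$ be the line bundle with fibre $E_-/E$, and let $\mathcal L_x$ be the universal quotient. As in \cite[Section 2]{Neg}, the scheme $\mathfrak Z$ is both
\[
\PP(\RHom(\C_x,E)[1])\to M_n\times S\quad\text{and}\quad\PP(\RHom(E_-,\C_x))\to M_{n-4}\times S.
\]
The two complexes have classes $-\EE\otimes K^{-1}$ and $\EE_-^\vee$. The bundle $\O(1)$ is $\mathcal L^{-1}$ in the first case and $\mathcal L$ in the second. We have
\[
T^{\vir}_{M_n}-T^{\vir}_{M_{n-4}}=\RHom(E_-,\mathcal L_x)+\RHom(\mathcal L_x,E).
\]
So both descriptions give the same virtual tangent class, and hence the same virtual class by Lemma \ref{siebert}.

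The sheaves $\EE$ and $\EE_-$ have the same determinant. Put $w=c_1(\mathcal L)-\frac12c_1(\EE)|_x$. Push the class $(-w-K)^{k-3}\exp(\sum_l\int_St_lp_l(\EE))$ from $\mathfrak Z$ to $S$, using \eqref{push}. The first projection replaces $(-w-K)^{k-3}$ by $p_k$. The second projection gives $W_k\cdot\exp(\sum_l\int_St_lp_l)$, evaluated on $\EE_-$. Summing over $n$ proves the claim.
\end{proof}

\subsection{Universality}

\begin{proposition}\label{structure}
Let $\Omega\in\KK[\![\bp,K,D,\se]\!]$ have only terms of degree at least 3. There exist $A_1,\dots,A_6\in1+\Lambda\KK[\![\Lambda]\!]$, depending only on $\Omega$, such that
\begin{gather*}
\sum_n\Lambda^n\int_{[M_n]^{\vir}}e^{\int_S\Omega}=\Big[\sum_a\varepsilon_a\,\Pi_a(\Lambda)\Big],\\
\Pi_a=A_1^\chi A_2^{K^2}A_3^{aK}A_4^{D^2}A_5^{aD}A_6^{g-1}.
\end{gather*}
The series $A_1,A_2,A_3$ depend only on $\Omega|_{D=0}$. Moreover, $\Pi_{K-a}(-\Lambda)=\Pi_a(\Lambda)$ whenever $a^2=aK$.
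\end{proposition}
\begin{proof}
\emph{Step 1.} We construct a universal series $F(\bt;\Lambda,a,K,\se)$ such that
\begin{equation}\label{local}
\mathsf D=\Big[\sum_a\varepsilon_a\,e^{\int_SF}\Big].
\end{equation}
We have $\int_Sp_2=(n+3\chi)/4$ and $12\chi=\int_S(K^2+\se)$. So Theorem \ref{gny} says that \eqref{local} holds at $t_3=t_4=\dots=0$, with
\[
F_0=4\Lambda^2e^{t_2/2}+4\Lambda(K-2a)e^{t_2/4}+\tfrac1{16}(K^2+\se)\,t_2 .
\]

Give $t_2$ weight 0, and give $t_k$ weight $k$ for $k\ge3$. Put $W=\sum_{k\ge3}t_kW_k$. Consider a monomial $t_{l_0}\cdots t_{l_m}$ with all $l_j\ge3$. Its coefficient in $W$ is $e^{t_2}$ times a polynomial in $\bp,K,\se$ of degree $\sum_jl_j-4-2m$. Therefore $W(\bt,\nabla)$ raises the weight by at least 4. For the same reason, the part of $W\langle F\rangle$ of a given weight only involves parts of $F$ of smaller weight. Hence the equation
\[
\sum_{k\ge3}t_k\partial_kF=\Lambda^4\,W\langle F\rangle
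\]
has a unique solution with weight zero part $F_0$. By \eqref{wkb} and Proposition \ref{ward}, both sides of \eqref{local} are annihilated by
\[
\sum_{k\ge3}\int_St_k\nabla_k-\Lambda^4\int_SW(\bt,\nabla).
\]
The first term counts the variables $t_{k,\alpha}$ with $k\ge3$, so it is invertible in positive weight. The two sides agree in weight zero, and \eqref{local} follows by induction.

If we set $\deg\Lambda=1$ and $\deg t_k=2-k$, the recursion shows that $F$ is homogeneous of degree 2. It also shows that $F$, like $F_0$, is invariant under $(\Lambda,a)\mapsto(-\Lambda,K-a)$.

\emph{Step 2.} Introduce a variable $\beta$ of degree $-1$. Let $\Omega_\beta$ be obtained by multiplying the degree $j$ part of $\Omega$ by $\beta^{j-2}$. Inserting $\exp(r\int_S\Omega_\beta)$ in $\mathsf D$ amounts to applying the operator $\exp(r\int_S\Omega_\beta(\nabla))$. By \eqref{wkb}, this replaces $F$ in \eqref{local} by the solution of
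\[
\partial_rF^{r}=\Omega_\beta\langle F^{r}\rangle,\qquad F^{r}|_{r=0}=F.
\]
Since $\beta$ divides $\Omega_\beta$, the solution is a power series in $\beta$ whose coefficients are polynomial in $r$. It has the same homogeneity and symmetry as $F$.

Now set $r=1$ and $\bt=0$. By homogeneity, $\int_SF^{1}$ is a universal linear combination of $\int_S\se$ and the intersection numbers of $K,a,D$, with coefficients in $\beta\Lambda\,\KK[\![\beta\Lambda]\!]$. Setting $\beta=1$ and using $a^2=aK$ finishes the proof.
\end{proof}

\section{Quot schemes on the curve}\label{sec:quot}

The forgetful map $\pi\colon P\to M_n$ is the relative Quot scheme of rank 1 subsheaves $L\subset E|_D$. It has a relative obstruction theory with tangent class $T_\pi=\RHom_D(L,N)$. By \eqref{ext} and Lemma \ref{siebert}, we have $T=T^{\vir}_{M_n}+T_\pi$ and $[P]^{\vir}=\pi^![M_n]^{\vir}$. In this section, we integrate along $\pi$. Put $s=z^{1/2}$ and
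\[
J=2\big(s+s^{-1}-y^{1/2}-y^{-1/2}\big).
\]

\begin{proposition}\label{insertion}
There exist universal series $f_1,f_2\in\KK[\![\bp]\!]$ without constant term such that
\begin{align*}
&\sum_\ell s^{\ell+2-2g}\,\pi_*\big(\sX(T_\pi)\cap[P]^{\vir}\big)\\
&\qquad=\sum_{\nu=0,1}(-1)^{\nu c_1D}\Big(J^{g-1}e^{\int_S(Df_1+\frac12D(K+D)f_2)}\Big)\Big|_{s\mapsto(-1)^\nu s}\cap[M_n]^{\vir}.
\end{align*}
\end{proposition}

This is a formula of Vafa-Intriligator type. Our use of localization on Quot schemes follows Marian-Oprea \cite{MO}. The additional difficulty is that $E|_D$ and $L$ may have torsion.

The map $\pi^!$ commutes with proper push-forward. So we may replace $[M_n]^{\vir}$ by the fundamental class of a smooth projective variety $B$ mapping to $M_n$. Let $\cF$ be the pull-back of $\EE|_D$ to $B\times D$. For the rest of this section, integrals over moduli spaces denote virtual push-forwards to $B$.

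\subsection{A residue formula}
Let $P_\ell\to B$ be the pull-back of $P$. Let $Q_k\to B$ be the Quot scheme of torsion subsheaves $\cT\subset\cF$ of length $k$. Let $\mathcal P$ be a Poincar\'e bundle on $\Pic(D)\times D$, normalized at a point. Put
\begin{gather*}
L'=\mathcal Pe^x,\qquad \Phi(L)=\sX(\RHom_D(L,\cF-L)),\\
N_x=\RHom_D(L',\cF-\cT)-\RHom_D(\cT,L').
\end{gather*}

\begin{lemma}\label{residue}
We have
\[
\int_{P_\ell}\Phi(L)=-\sum_{k\ge0}\Res_x\int_{\Pic^{\deg L-k}(D)\times Q_k}\frac{\Phi(L'+\cT)}{\eu(N_x)} .
\]
\end{lemma}
\begin{proof}
Choose a line bundle $A$ on $D$ with $\rho:=\chi(L,A)\ge1$. Consider the Quot scheme of rank 1 subsheaves $L\subset\cF\oplus Ae^\lambda$ of the given degree, where $\C^*$ scales $A$ with equivariant parameter $\lambda$. The integral of $\lambda^{\rho-1}\Phi(L)$ over this scheme has no residue in $\lambda$. We compute the residue by virtual localization \cite{GP}, one homogeneous part of $\Phi$ at a time.

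One fixed locus is $P_\ell$. Its normal class $\RHom_D(L,Ae^\lambda)$ has rank $\rho$, so it contributes $\int_{P_\ell}\Phi$.

On the other fixed loci, $L=\cT\oplus L'$ with $\cT\subset\cF$ torsion and $L'\subset Ae^\lambda$ invertible. Such a locus is the product of $Q_k$ and $\PP(\RHom_D(\mathcal P,A))$, and $L'=\mathcal Pe^x$ with $x=\lambda-h$. Its normal class is $N_x+\RHom_D(\cT,Ae^\lambda)$. By \eqref{push}, it contributes
\[
\Res_\lambda\Res_h\int_{\Pic\times Q_k}\frac{\Phi(L'+\cT)}{\eu(N_x)}\cdot
\frac{\lambda^{\rho-1}\eu(\Ext^1_D(\cT,A)e^\lambda)}{\eu(\RHom_D(\mathcal P,A)e^h)} .
\]
The coefficient of $\lambda^{-1}$ in $(\lambda-h)^j$ is zero unless $j=-1$. So we may substitute $\lambda=x+h$ and replace $\Res_\lambda$ by $\Res_x$. The first fraction is then independent of $h$. The second is a Laurent polynomial in $h$ with highest term $h^{\rho-1+k-(\rho+k)}=h^{-1}$, so its residue is 1.
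\end{proof}

\subsection{Integrating out the torsion}
The integrand in Lemma \ref{residue} is unchanged if we twist $\cF,\cT,L'$ by $(\det\cF)^{-1/2}$. We do so from now on, absorbing a nilpotent class from $B$ into $x$. Then $\ch_1\cF=0$, the Chern classes of $\cF$ are the restrictions of $\bp$, and
\[
\xi:=c_1(L')=x+\gamma-\tfrac m2\,\pt,\qquad \ell=m-2k,\qquad m\equiv c_1D\bmod2 .
\]
Here $\gamma^2=-2\theta\,\pt$, and $\theta$ is the theta class of $\Pic(D)$.

Put $\psi(x)=\sx(e^{-x})$. We separate the summand $2\RHom_D(L',\O)$ of $N_x$ from the rest. By Grothendieck-Riemann-Roch,
\begin{equation}\label{integrand}
\frac{\Phi(L'+\cT)}{\eu(N_x)}=(-\kappa)^{g-1}\psi^{m+2-2g}\,e^{2\theta\psi'/\psi}\,(-\kappa^{-2})^k\,e^{\int_DG}.
\end{equation}
Here $G$ is a universal power series without constant term in $\bp$, $\se$, and the $\ch_j\cT$ for $j\ge1$. Its coefficients are Laurent series in $\xi$, to be expanded around $x$. No logarithms occur. Indeed $\ch_0$ and $\ch_1$ of $\cF-2$ vanish, and the terms $\ch_1\cT\cdot\log(\mp\xi)$ coming from $\RHom_D(L',\cT)$ and $\RHom_D(\cT,L')$ combine to the sign $(-1)^k$. In particular, the coefficient of $\ch_1\cT$ in $G$ is a power series in $\xi$ without constant term.

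Let $\widetilde Q_k$ parametrize $\cT\subset\cF$ together with a complete flag of subsheaves of $\cT$. The map $\widetilde Q_k\to Q_k$ is pulled back from the corresponding map of stacks of torsion sheaves on $D$. That map is projective and generically finite of degree $k!$, and both stacks are smooth. Hence $\int_{Q_k}=\frac1{k!}\int_{\widetilde Q_k}$.

By Lemma \ref{siebert}, we may evaluate the latter integral on the tower whose steps are $\PP(\RHom_D(\C_p,\cF/\cT))$, with $p\in D$. By \eqref{push}, each step acts on an insertion $\Xi$ by
\[
(\mathsf H\,\Xi)(\cT)=\int_D\Res_h\ \eu\big((\cF-\cT)\otimes T_De^h\big)\ \Xi(\cT+e^{-h}\C_p).
\]
So $\sum_kb^k\int_{Q_k}\Xi=(e^{b\mathsf H}\Xi)(0)$. By \eqref{shift}, we have $e^{b\mathsf H}e^{\int_DG}=e^{\int_DG_b}$, where $G_0=G$ and
\[
\partial_bG_b=\Res_h\ \eu\big((\cF-\cT)\otimes T_De^h\big)\exp\Big(\partial_\delta G_b+\frac{\se}2\partial^2_\delta G_b\Big).
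\]
Here $\delta=e^{-h}(1-\se/2)$ is the shift of $\ch\cT$.

Since $\cF-\cT$ has rank 2, only its Chern classes of degree at least 3 contribute to the residue. By induction, the coefficient of $b^k$ in $G_b$ has degree at least $2k+1$ in $\bp,\se,\ch\cT$. So $G_b$ is polynomial in $b$ in each degree. Write
\[
G_b|_{\cT=0}=G^0(\bp,\xi)+\se\,G^1(\bp,\xi).
\]
Both $G^0$ and $G^1$ vanish at $\bp=0$. At the end we will set $b=-\kappa^{-2}s^{-2}$.

\subsection{Proof of Proposition \ref{insertion}}
As $H^1(S,\Q)=0$, we can write $p_j|_D=\bar p_j+\dot p_j\,\pt$ with $\bar p_j,\dot p_j\in H^*(B)$. Then
\[
\int_DG_b\big|_{\cT=0}=\sum_j\dot p_j\,\partial_jG^0-\tfrac m2\,\partial_xG^0-\theta\,\partial_x^2G^0+(2-2g)G^1,
\]
where the right-hand side is evaluated at $(\bar\bp,x)$. Put $\omega=\psi^{-1}\exp(\frac12\partial_xG^0)$. The terms involving $m$ and $\theta$ combine to $\omega^{-m}e^{-2\theta\omega'/\omega}$. Integrating over $\Pic(D)$ in Lemma \ref{residue}, we find
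\begin{gather*}
\sum_\ell s^\ell\int_{P_\ell}\Phi=2\sum_{m\equiv c_1D}s^m\Res_x\Big(\omega^{-m}\,\frac{\omega'}\omega\,\Gamma\Big),\\
\Gamma=\Big(2\kappa\,\frac{\omega'}\omega\,\psi^{-2}e^{-2G^1}\Big)^{g-1}e^{\sum_j\dot p_j\partial_jG^0}.
\end{gather*}
Modulo the nilpotent classes $\bar\bp$, the series $\omega$ has a simple zero at $x=0$. So we can use $\omega$ as the formal coordinate, and the residue is the coefficient of $\omega^m$ in $\Gamma$. The sum is therefore
\[
\Gamma|_{\omega=s}+(-1)^{c_1D}\,\Gamma|_{\omega=-s}.
\]

The equation $\omega=s$ defines a universal series $x=x(\bar\bp)$ over $\KK$. Along it, $\partial_xG^0=2\log(s\psi(x))$ is a function of $x$ alone. Thus the 1-form
\[
\sum_j\partial_jG^0\,d\bar p_j=dG^0-\partial_xG^0\,dx
\]
is closed. Let $f_1$ be its primitive without constant term. Then $\sum_j\dot p_j\partial_jG^0=\int_SDf_1(\bp)$.

We have $-\kappa\psi'=(\psi-y^{1/2})(\psi-y^{-1/2})$. So the bracket in $\Gamma$ equals $s^2J$ at $\bar\bp=0$, and we can write it as $s^2Je^{f_2(\bar\bp)}$. Since $g-1=\frac12D(K+D)$, the proposition follows. \qed

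\section{Blow-up equations}\label{sec:blowup}

In this section, we prove blow-up formulas for parabolic sheaves, both on K3 surfaces and for framed sheaves on $\PP^2$. Without parabolic structure, they are due to Yoshioka, Li-Qin, and G\"ottsche \cite{Yos1,LQ,Got} and to Kuhn-Leigh-Tanaka \cite{KLT}, respectively. We adapt the stratification used in the former papers. Blow-up formulas with surface defects appear in the physics literature in \cite{JN}.

\subsection{Split sheaves}
An ideal sheaf $\cI$ of finite colength on $\cS$ corresponds to a pair of ideal sheaves on $S$ with $I(-D)\subset I'\subset I$. The Hilbert scheme $\Hilb(\cS)$ is smooth, with tangent class $R\Gamma(\O)-\RHom(\cI,\cI)$. Let $\Hilb^{n,k}(\cS)$ be the part where $I$ has colength $n$ and $I/I'$ has length $k$. It is the relative Quot scheme of length $k$ quotients of $I|_D$ over $\Hilb^n(S)$.

Every decomposable parabolic sheaf has the form $\cJ_0\oplus\cJ_1$, where $\cJ_j$ is the product of an ideal sheaf $\cI_j$ and a line bundle, and
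\[
c_1(\cJ_0)-c_1(\cJ_1)=a+\cD,\qquad a\in\Pic(S).
\]
There are two types $\nu\in\{0,1\}$. For $\nu=0$, there are line bundles $A_0,A_1$ on $S$ with
\[
(E_0,E_0')=(I_0A_0,\,I_0'A_0),\qquad(E_1,E_1')=(I_1'A_1,\,I_1A_1(-D)).
\]
For $\nu=1$ the indices are interchanged. In both cases $c_1(A_0)-c_1(A_1)=a+\nu D$, so that $c_1\equiv a+\nu D$ modulo 2.

Put $\sN_{ij}=R\Gamma(\O)-\RHom(\cJ_i,\cJ_j)$. On any smooth projective surface, define
\[
\sG^\nu_{S,D}(a,w)=\sum_X\mathsf m(\Delta,\ell)\int_X\sX(T_X)\,\sx(\sN_{01}w)\,\sx(\sN_{10}w^{-1}).
\]
Here $X$ runs over the components of $\Hilb(\cS)^2$, and $\Delta,\ell$ are the invariants of $\cJ_0\oplus\cJ_1$.

\subsection{The equations}
Let $S_0$ be $\PP^2$ or a K3 surface. For $k\in\{0,1,2\}$, let $f\colon Y\to S_0$ be obtained by blowing up a point $o$, and then $k$ distinct points of the exceptional curve. For $\PP^2$ we choose all centres to be torus fixed. Let $C_0,\dots,C_k$ be the total transforms of the exceptional curves. We take
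\[
D=C_0-C_1-\dots-C_k\cong\PP^1 .
\]
We identify $\epsilon\in\{0,1\}^{k+1}$ with the class $\sum_j\epsilon_jC_j$.

In the K3 case, fix a polarization $H_0$ and an algebraic class $c$ with $cH_0$ odd. On $Y$ we use $H=rH_0-2Z$, where $Z$ is exceptional, $-Z$ is $f$-ample, and $r$ is odd and large depending on $\Delta$. Then $E$ is stable if and only if $f_*E$ is stable.

\begin{proposition}\label{blowup}
Put $\mathsf B_\epsilon=R\prod_{j=0}^k\big(\Theta_{\epsilon_j}(z)/\eta^2\big)$.
\begin{enumerate}
\item If $S_0$ is a K3 surface, then $\sZ^{\hor}_{Y,D,c+\epsilon}=\mathsf B_\epsilon\,\sZ^{\hor}_{S_0,\varnothing,c}$.
\item If $S_0=\PP^2$, then $\sum_{\nu,a}\sG^\nu_{Y,D}(a,w)=\mathsf B_\epsilon\,\sG^0_{\PP^2,\varnothing}(0,w)$. The sum is over $\nu\in\{0,1\}$ and $a\in\bigoplus_j\Z C_j$ with $a+\nu D\equiv\epsilon$ modulo 2.
\end{enumerate}
If $k=0$ and $D$ is replaced by $\varnothing$, both statements hold with $\mathsf B_\epsilon=\Theta_\epsilon(y)/\eta^2$.
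\end{proposition}

We first show that the two ratios agree, and then compute the second one.

\begin{lemma}\label{motivic}
Statements (1) and (2) hold with some common series $\mathsf B_\epsilon$ which is independent of $w$.
\end{lemma}
\begin{proof}
In case (1), let $P$ be the moduli space of stable parabolic sheaves on $Y$. In case (2), let $P$ be the moduli space of parabolic sheaves on $Y$ framed along the line at infinity $l_\infty$. The latter is a relative Quot scheme over the moduli space of framed sheaves \cite{BM}.

Both spaces are smooth, by Serre duality. In case (1), a trace-free Higgs field gives a trace-free endomorphism of the stable bundle $(f_*E)^{\vee\vee}$, so it is zero. In case (2), a map $\cE\to\cE(K+\cD+l_\infty)$ vanishes on a general line.

For $\cE\in P$, let $E^\circ$ be the sheaf on $S_0$ which is locally free at $o$ and agrees with $E$ away from $o$. Let $M^\circ$ be the moduli space of stable, respectively framed, sheaves on $S_0$ which are locally free at $o$. After trivializing $E^\circ$ near $o$, the fibre of $\cE\mapsto E^\circ$ becomes the set of parabolic sheaves with
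\[
\O_Y^{2}(-mC_0)\subset E(-D)\subset E'\subset E\subset\O_Y^{2}(mC_0)
\]
and with prescribed $\epsilon$, $\ell$, and $\Delta(E)-\Delta(E^\circ)$. These sheaves form a bounded family, and $\Delta(E)\ge\Delta(E^\circ)$, because they can be viewed as framed sheaves. So one $m\gg0$ suffices. The fibre is then a projective scheme $W$, which is the same for both choices of $S_0$. The group $\mathrm{GL}_2(\O_{S_0,o}/\mathfrak m_o^{2m})$ acts on $W$, and the disjoint union of the associated $W$-bundles over the spaces $M^\circ$ maps bijectively to $P$.

This group is special, so the bundles are Zariski locally trivial. In the Grothendieck ring of varieties, we obtain an identity of generating series
\begin{equation}\label{groth}
\sum[P]=\Big(\sum[W]\Big)\Big(\sum[M^\circ]\Big).
\end{equation}
The same identity holds with $(Y,D)$ replaced by $(S_0,\varnothing)$. The difference $\dim P-\dim M^\circ$ depends only on the local invariants. Taking symmetrized $\chi_y$-genera and dividing proves (1), where $\mathsf B_\epsilon$ is the ratio of the two local series.

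For (2), let $\mathbb T$ be the product of the torus of $\PP^2$ and the torus scaling the second summand of the framing by $w$. For $r\gg0$, the assignment $\cE\mapsto f_*(E(-rZ))$ is an equivariant morphism from $P$ to a moduli space of framed sheaves on $\PP^2$. Compose it with the projective map to the Uhlenbeck space $M^0$. We regard Uhlenbeck spaces as embedded in one another by adding multiples of $o$.

The map $P\to M^0$ is proper. To see this, take a family over the fraction field of a discrete valuation ring whose image in $M^0$ extends. Then $E$ extends away from the exceptional locus of the closed fibre. This locus has codimension 2, and the direct image across it is a flat family of torsion free sheaves. The flag extends by properness of the Quot scheme.

On each stratum, the map to $M^0$ factors through $E^\circ$. The semidirect product of $\mathbb T$ with the structure group above is again special. So \eqref{groth} holds in the Grothendieck group of varieties over each finite approximation to the Borel construction of $M^0$. Apply the Hirzebruch class transformation \cite{BSY,Web}, and localize at the unique $\mathbb T$-fixed point of $M^0$. We find that the series of equivariant $\chi_y$-genera for $(Y,D)$ and for $(\PP^2,\varnothing)$ have ratio $\mathsf B_\epsilon$.

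The $\mathbb T$-fixed points of $P$ are the split sheaves whose ideals are monomial and cosupported over $o$. The tangent space at such a point is $T_X+\sN_{01}w+\sN_{10}w^{-1}$. Multiply both series by the contribution of monomial ideals at the two fixed points on $l_\infty$. By localization on $\Hilb(\cS)^2$, we obtain the torus equivariant versions of the two series in (2). Now take the non-equivariant limit, keeping $w$.
\end{proof}

\begin{lemma}\label{rankone}
For the root stack $\cS$ of $(Y,D)$ with $S_0=\PP^2$, we have
\[
\sum_{n,j}q^nz^j\,\widehat\chi_{-y}(\Hilb^{n,j}(\cS))
=\frac{\sum_nq^n\,\widehat\chi_{-y}(\Hilb^n(Y))}{\prod_{n\ge0}(1-y^{1/2}zq^n)(1-y^{-1/2}zq^n)} .
\]
\end{lemma}
\begin{proof}
Use a generic one-parameter subgroup close to the one which fixes $D$ pointwise. A fixed point contributes $y^{-d/2}$, where $d$ is the number of positive tangent weights minus the number of negative ones.

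At a fixed point on $D$, the stack $\cS$ is $[\C^2/\mu_2]$. A monomial ideal is a partition, whose rows we take in the direction normal to $D$. A row of length $m$ has weight $q^{\lfloor m/2\rfloor}z^{m\bmod2}$. The tangent space is the $\mu_2$-invariant part of the usual sum
\[
\sum_{\text{boxes}}\big(t_1^{-\mathrm{leg}}t_2^{\mathrm{arm}+1}+t_1^{\mathrm{leg}+1}t_2^{-\mathrm{arm}}\big),
\]
where the normal weight $t_2$ is odd, positive, and dominant.

Let $d_0=\pm1$ be the sign of $t_1$. A box contributes $d_0$ to $d$ if its arm is zero, $+1$ if its arm is odd, and $-1$ otherwise. So an even row contributes $d_0+1$, as does any row for the ordinary Hilbert scheme. An odd row contributes $d_0$. The sign $d_0$ takes opposite values at the two fixed points on $D$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{blowup}]
We let $w\to\infty$ in (2). Then $\sx(\sN_{01}w)\sx(\sN_{10}w^{-1})$ tends to $y^{-d/2}$, where $d=\rk\sN_{01}-\rk\sN_{10}$.

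Take $\nu=0$. Write $a=2\sum_jn_jC_j$ with $n_j\in\Z+\epsilon_j/2$, and $X=\Hilb^{m_0,k_0}\times\Hilb^{m_1,k_1}$. By \eqref{ext} and Riemann-Roch,
\begin{gather*}
\Delta=\sum_jn_j^2+m_0+m_1+k_1,\qquad \frac\ell2=n_0-\sum_{j\ge1}n_j+k_0-k_1,\\
d=-(K+D)a+k_0-k_1+1=4n_0+k_0-k_1+1 .
\end{gather*}
Interchanging the two summands gives the terms with $\nu=1$, and replaces $d$ by $-d$. By \cite{GS}, the ratio of the Hilbert scheme series of $Y$ and of $\PP^2$ is $\prod_n(1-q^n)^{-k-1}$. So Lemma \ref{rankone} gives
\[
\mathsf B_\epsilon=\frac{\prod_{j\ge1}\Theta_{\epsilon_j}(z)}{\eta^{2k+2}}
\left(\frac{\Theta_{\epsilon_0}(zy^2)}{\vartheta(z)\vartheta(zy)}+\frac{\Theta_{\epsilon_0}(zy^{-2})}{\vartheta(z)\vartheta(z/y)}\right).
\]
It remains to prove that
\[
\frac{\Theta_\epsilon(zy^2)\vartheta(z/y)+\Theta_\epsilon(zy^{-2})\vartheta(zy)}{\vartheta(z)}=\frac{\vartheta(y^2)}{\vartheta(y)}\,\Theta_\epsilon(z).
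\]
Call the left-hand side $h_\epsilon(\zeta)$. It satisfies $h_\epsilon(\zeta+1)=(-1)^\epsilon h_\epsilon(\zeta)$ and $h_\epsilon(\zeta+\tau)=q^{-1/4}z^{-1/2}h_{\epsilon+1}(\zeta)$. It is holomorphic, because the numerator vanishes at $\zeta=0$. Comparing Fourier coefficients, $(h_0,h_1)$ is a multiple of $(\Theta_0,\Theta_1)$. Setting $z=y$ determines the multiple.

For $k=0$ and $D=\varnothing$, we have $d=-Ka=2n_0$, and the same limit gives $\Theta_\epsilon(y)/\eta^2$.
\end{proof}

\section{From blow-up equations to Vafa-Witten invariants}\label{sec:solve}

\subsection{Solving the equations}
Let $B,C,U_\nu,W_\nu,J_\nu$, for $\nu=0,1$, be non-zero elements of the field $\KK(\!(q^{1/12})\!)$. Consider the monomials
\begin{equation}\label{monomial}
\Psi^\nu_a=B^{K^2}C^{aK}U_\nu^{D^2}W_\nu^{aD}J_\nu^{g-1}.
\end{equation}
On the surface $Y$ of Section \ref{sec:blowup}, write $\epsilon+\nu$ for the element of $\{0,1\}^{k+1}$ congruent to $\epsilon+\nu D$.

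\begin{lemma}\label{solve}
Let $u,v$ be vectors with non-zero entries and $v_0^4\ne v_1^4$. Suppose that $B^{-1}C^{-i}=v_i/\eta^2$ for $i=0,1$. Suppose also that, for $k=0,1,2$ and all $\epsilon$, we have on $Y$
\begin{equation}\label{system}
\Psi^0_{\epsilon}+\Psi^1_{\epsilon+1}=B^{K_{S_0}^2}\,R\prod_{j=0}^k\frac{u_{\epsilon_j}}{\eta^2}.
\end{equation}
Then $\Psi_a^\nu=\Psi_a(\sigma^\nu u,v)$ for all $S,D,a$.
\end{lemma}
\begin{proof}
For $i\in\{0,1\}$, put $\rho_{\nu,i}=B^{-1}C^{-i}U_\nu^{-1}W_\nu^i$ and $\alpha_{\nu,i}=\rho_{\nu,i}W_\nu^{-2i}J_\nu^{-1}$. For $a\in\{0,1\}^{k+1}$, we have
\[
\Psi^\nu_a=B^{K_{S_0}^2}\alpha_{\nu,a_0}\prod_{j\ge1}\rho_{\nu,a_j}.
\]
Take $\epsilon_0=0$ and $\epsilon_1=\dots=\epsilon_k=i$, reading indices modulo 2. Then \eqref{system} gives
\[
\alpha_{0,0}\,\rho_{0,i}^k+\alpha_{1,1}\,\rho_{1,i+1}^k=(\alpha_{0,0}+\alpha_{1,1})(u_i/\eta^2)^k,\qquad k=0,1,2,
\]
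and $\alpha_{0,0}+\alpha_{1,1}\neq0$. Multiply the equations for $k=0,2$ and subtract the square of the one for $k=1$. We get $\alpha_{0,0}\alpha_{1,1}(\rho_{0,i}-\rho_{1,i+1})^2=0$. Hence $\rho_{\nu,i}=u_{i+\nu}/\eta^2$, that is,
\[
U_\nu=\frac{v_0}{u_\nu},\qquad W_\nu=\frac{u_{\nu+1}v_0}{u_\nu v_1}.
\]
The two equations with $k=0$ now read
\[
\frac{u_\nu^2}{J_\nu}+\frac{v_1^2}{v_0^2}\cdot\frac{u_{\nu+1}^2}{J_{\nu+1}}=R\,u_\nu^2,\qquad\text{so that}\qquad
J_\nu=\frac{u_\nu^2\,(v_0^4-v_1^4)}{R\,v_0^2\,(u_\nu^2v_0^2-u_{\nu+1}^2v_1^2)} .
\]
Substituting in \eqref{monomial} and using $2g-2=D^2+KD$ gives \eqref{Psi}.
\end{proof}

For the rest of this section, $u,v$ are the vectors of theta functions from the introduction.

\subsection{Horizontal contribution}

\begin{proof}[Proof of Theorem \ref{main}, horizontal part]
By Grothendieck-Riemann-Roch, $\sX(T^{\vir}_{M_n})$ equals $(-\kappa)^n\exp\int_S\Omega$, for a universal $\Omega(\bp,K,\se)$ with terms of degree at least 3. Combine \eqref{hor0} with Propositions \ref{insertion} and \ref{structure}, rescaling $\Lambda$ by $-\kappa$ in the latter. With $\Lambda=q^{1/4}$ and $q_*=q^{-\chi/4+K^2/12+(g-1)/6}$, we obtain
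\begin{equation}\label{horstr}
\sZ^{\hor}_{S,D,c_1}=q_*[f],\qquad q_*f=4A^\chi\sum_{\nu,a}\SW(a)(-1)^{(a+\nu D)c_1}\Psi^\nu_a .
\end{equation}
Here $A$ is universal with leading term $\frac12q^{-1/4}$, and the $\Psi^\nu_a$ are universal monomials of the form \eqref{monomial}. The same $A,B,C$ occur for $D=\varnothing$.

The symmetry in Proposition \ref{structure} gives $f(-\Lambda)=(-1)^{\chi+c_1^2}f(\Lambda)$. So $f$ has exponents in only two residue classes modulo 4, and
\begin{equation}\label{project}
[f]=\tfrac12\big(f(\Lambda)+i^{c_1^2+3\chi}f(i\Lambda)\big).
\end{equation}

Let $S_0$ be an elliptic K3 surface with irreducible fibres, fibre class $F$, and section $\Sigma$. Take $H_0=\Sigma+3F$. Both $c=F$ and $c=\Sigma$ have odd degree, and their squares are $0$ and $-2$. On $S_0$, and on each blow-up $Y$, the two choices of $c$ give the same series $f$ and select its two residue classes. So we may drop the brackets in any identity which holds for both choices.

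On $S_0$ the only basic class is 0, and $M_n$ is deformation equivalent to $\Hilb^{n/2}(S_0)$ \cite{Yos2}. By \cite{GS},
\[
4q^{1/2}A^2=\prod_{n\ge1}(1-q^{n/2})^{-20}(1-yq^{n/2})^{-2}(1-y^{-1}q^{n/2})^{-2}.
\]
Hence $A=\frac12\varphi(\frac\tau2,\mu)$.

On $Y$ the basic classes are the elements of $\{0,1\}^{k+1}$, each with $\SW=1$. We have $u_\epsilon=u^{(1)}_0+(-1)^\epsilon u^{(1)}_1$, and likewise for $v$. Take the finite Fourier transform in $\epsilon$ of Proposition \ref{blowup}(1). For $D=\varnothing$, it gives $B^{-1}C^{-i}=v_i^{(1)}/\eta^2$. For $D\neq\varnothing$, it gives \eqref{system} with $u^{(1)}$ in place of $u$. By Lemma \ref{solve},
\[
\Psi^\nu_a=\Psi_a(\sigma^\nu u^{(1)},v^{(1)}).
\]

Finally, the substitution $\Lambda\mapsto i\Lambda$ sends $u^{(1)},v^{(1)}$ to $u^{(i)},v^{(i)}$. It sends $q^{1/4}\varphi(\frac\tau2,\mu)$ to $iq^{1/4}\varphi(\frac{\tau+1}2,\mu)$, and it fixes $q^{-1/12}\eta^2$ and $q^{1/6}R$. So \eqref{horstr} and \eqref{project} give the last two terms of \eqref{formula}, except for the factor $\kappa^\chi$. This factor comes from the normalization of $A$: since $\varphi(\frac\tau2,\mu)$ has leading term $\kappa^{-1}q^{-1/4}$, the product formula above gives precisely $A=\frac12\kappa\,\varphi(\frac\tau2,\mu)$, and we suppressed $\kappa$ when quoting it. Restoring it proves the horizontal part.
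\end{proof}

\subsection{Vertical contribution}

A fixed pair with $\phi\ne0$ has $\cE=\cJ_0\oplus\cJ_1y^{-1}$. Its Higgs field is a non-zero map $\cI_0\to\cI_1(\beta)$, where $\beta=K-a$. So the vertical fixed loci are the nested Hilbert schemes $\iota\colon\mathcal H\hookrightarrow X\times|\beta|$ on which the tautological section maps $\cI_0$ into $\cI_1(\beta)$. Put
\[
\CO=R\Gamma(\O(\beta))-\RHom(\cI_0,\cI_1(\beta)).
\]
The fixed part of $T-yT^\vee$ is $T_X+T^{\vir}_{|\beta|}-\CO(1)$. The next lemma carries an argument of Gholampour-Thomas \cite{GT1,GT2} over to $\cS$.

\begin{lemma}\label{gt}
On an affine bundle over $X$, the class $\CO$ is represented by a vector bundle. Moreover,
\[
\iota_*[\mathcal H]^{\vir}=\SW(\beta)\,c_{\rk\CO}(\CO)\cap[X\times\pt].
\]
\end{lemma}
\begin{proof}
Let $Z_j$ be the substack defined by $\cI_j$. Then $\CO=\RHom(\cI_0,\O_{Z_1}(\beta))+\mathcal V$, where $\mathcal V=\Ext^2(\O_{Z_0},\O(\beta))$ is a vector bundle. The first summand is a complex of bundles $[C^0\to C^1]$. Its cokernel is $\Ext^2(\O_{Z_0},\O_{Z_1}(\beta))$, which is a quotient of $\mathcal V$.

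Pass to an affine bundle with affine total space, and lift this quotient map to $\mathcal V\to C^1$. Then $C^0\oplus\mathcal V\to C^1$ is surjective, and its kernel is a vector bundle of class $\CO$. Over $|\beta|$, the composite $\cI_0\to\O(\beta)\to\O_{Z_1}(\beta)$ defines a section of this bundle twisted by $\O(1)$. Its zero scheme is the pull-back of $\mathcal H$. Now apply Lemma \ref{siebert} and $[|\beta|]^{\vir}=\SW(\beta)[\pt]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, vertical part]
By Serre duality, $\sN_{10}=\CO^\vee+\frac12a(K-a)\,\O$. Since $\CO$ is represented by a bundle, $\sx(\CO^\vee w^{-1})$ is regular at $w=y^{-1}$. On the other hand, $\sx(y)=0$. So $\sG^\nu(a,w)$ is regular at $w=y^{-1}$ if $a(K-a)\ge0$, and it vanishes there if $a(K-a)>0$.

Suppose $\SW(\beta)\ne0$. Then $a$ is effective and $(a+\nu D)H$ is odd, hence positive. So all the corresponding pairs are stable. On $X\times\pt$, we have
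\[
T=T_X+\CO^\vee y+(\sN_{01}-\chi\O)y^{-1}-\chi(1+y)\O .
\]
The last term has even rank and cancels in $T-yT^\vee$. The Euler class in Lemma \ref{gt} cancels the factors $r$ attached to the fixed roots of $-\CO$. Since $\sx(y^{-1})=y^{1/2}+y^{-1/2}$, we conclude that
\[
\sZ^{\ver}_{S,D,c_1}=\Big(\frac{-1}{y^{1/2}+y^{-1/2}}\Big)^{\chi}\sum_\nu\sum_{a\equiv c_1+\nu D}\SW(a)\,\sG^\nu_{S,D}(a,y^{-1}).
\]

Next we show that $\sG^\nu$ is a monomial. Divide it by the term with $\cI_0=\cI_1=\O$. Push the integrals forward to $\Hilb^{n_0}(S)\times\Hilb^{n_1}(S)$, using \eqref{ext} and complete flags of the torsion quotients $I_j/I_j'$, as in Section \ref{sec:quot}. The result is a universal polynomial in integrals over $S$ of products of the $\ch(I_j)$ with $a,K,D,\se$. By \cite{EGL} and \cite[Section 5]{GNY1}, every coefficient of the normalized series is a universal polynomial in the Chern numbers of $(S,D,a)$. The normalized series is also multiplicative under disjoint unions. So it is a product of universal series raised to these Chern numbers, as in \cite{Laa}.

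If $a^2=aK$ and $w=y^{-1}$, the term we divided by is
\[
\mathsf m(\Delta,\ell)\,(y^{1/2}+y^{-1/2})^{-aK-aD+1-g},
\]
with $\Delta=-(a+\nu D)^2/4$ and $\ell=(-1)^{\nu+1}(a+\nu D)D$. Hence $\sG^\nu(a,y^{-1})=\widetilde A^\chi\,\Psi^\nu_a$ for a universal $\widetilde A$ and universal monomials of the form \eqref{monomial}. The same $\widetilde A,B,C$ occur for $D=\varnothing$. In that case, Thomas \cite{Tho} and Laarakker \cite[Theorem C]{Laa} computed the series with exponent $\chi$; see \cite[Section 1.1]{AKL}. Their result reads
\[
-\widetilde A/(y^{1/2}+y^{-1/2})=-\kappa\,\varphi(2\tau,2\mu).
\]

Finally, set $w=y^{-1}$ in Proposition \ref{blowup}(2). For $a=\sum_ja_jC_j$, we have $a(K-a)=\sum_ja_j(a_j-1)\ge0$. So only the classes $a\in\{0,1\}^{k+1}$ survive. We obtain $B^{-1}C^{-i}=v_i/\eta^2$ and \eqref{system}. Lemma \ref{solve} gives $\Psi^\nu_a=\Psi_a(\sigma^\nu u,v)$, which is the first term of \eqref{formula}.
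\end{proof}

\section{$S$-duality}\label{sec:sdual}

Regard $V=(V_c)$ as a vector indexed by $H^2(S,\Z/2)$. On such vectors, define
\[
(\sS f)_c=2^{-b_2/2}\sum_{c'}(-1)^{cc'}f_{c'},\qquad(\sT f)_c=i^{c^2}f_c .
\]
On $\C^2$, define $\mathsf s=\frac1{\sqrt2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ and $\mathsf t=\left(\begin{smallmatrix}1&0\\0&i\end{smallmatrix}\right)$. Put $\varpi=e^{\pi i/4}$. The signature of $S$ is $K^2-8\chi$, so Milgram's formula gives
\[
\sS^2=1,\qquad(\sS\sT)^3=\varpi^{K^2},\qquad\mathsf s^2=1,\qquad(\mathsf{st})^3=\varpi .
\]

For a matrix $\gamma$, write $V(\gamma)=V(\gamma u,\gamma v)$, leaving $\eta$ and $R$ unchanged. From \eqref{Psi} we read off
\begin{equation}\label{equiv}
V(\lambda\gamma)=\lambda^{-K^2}V(\gamma),\qquad V(\mathsf t\gamma)=\sT^{-1}V(\gamma),\qquad V(\sigma\gamma)=(-1)^\chi\,\sS\sT^2\sS\,V(\gamma),
\end{equation}
where $\lambda$ is a scalar. The second identity uses $a^2=aK$ and $(-1)^{g-1}=i^{-D^2-KD}$. The third holds because $\Psi_a(\sigma u,\sigma v)=\Psi_{K-a}(u,v)$, and $\sS\sT^2\sS$ is translation by $K$.

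Since $b_2=12\chi-K^2-2$, formula \eqref{formula} can be written as
\begin{gather*}
\bZ=\varphi_0^\chi\,V(1)+\varphi_1^\chi\,\sS V(\mathsf s)+\varphi_2^\chi\,\sT\sS V(\mathsf{st}),\\
\varphi_0=-\varphi(2\tau,2\mu),\qquad\varphi_1=32\,\varphi(\tfrac\tau2,\mu),\qquad\varphi_2=32\,\varphi(\tfrac{\tau+1}2,\mu).
\end{gather*}

\begin{proof}[Proof of Theorem \ref{sdual}]
Put $j=\sqrt{\tau/i}$. Under $(\tau,\mu,\zeta)\mapsto(-1/\tau,\mu/\tau,\zeta/\tau)$, the classical transformation laws give
\[
\eta\mapsto j\eta,\qquad u\mapsto je^{\frac{\pi i\zeta^2}{2\tau}}\mathsf su,\qquad v\mapsto je^{\frac{\pi i\mu^2}{2\tau}}\mathsf sv,\qquad R\mapsto-e^{\frac{\pi i(\mu^2-2\zeta^2)}\tau}R .
\]
Consequently,
\[
V(\gamma)\mapsto(-1)^{g-1}j^{K^2}e^{\frac{\pi i}{2\tau}\left((D^2+2KD)\zeta^2-(K^2+KD)\mu^2\right)}\,V(\gamma\mathsf s).
\]
The function $\varphi$ is a meromorphic Jacobi form of weight $-5$ and index $-\frac12$. Its character is that of $\eta^{-12}$, namely the sign character of $\mathrm{SL}_2(\Z/2)$. Hence
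\[
(\varphi_0,\varphi_1,\varphi_2)\mapsto\tau^{-5}e^{-2\pi i\mu^2/\tau}(\varphi_1,\varphi_0,-\varphi_2).
\]
Apart from the two scalar factors just found, $\bZ$ is therefore sent to
\[
\varphi_1^\chi\,V(\mathsf s)+\varphi_0^\chi\,\sS V(1)+(-\varphi_2)^\chi\,\sT\sS V(\mathsf{sts}).
\]
We must show that this equals $\sS\bZ$, and only the last term needs an argument. We have $\mathsf{sts}=\varpi\,\mathsf t^{-1}\sigma\,\mathsf{st}$. By \eqref{equiv},
\[
(-1)^\chi\,\sT\sS V(\mathsf{sts})=\varpi^{-K^2}(\sT\sS\sT\sS\sT)\,\sT\sS\,V(\mathsf{st})=\sS\sT\sS\,V(\mathsf{st}).
\]
This proves the first identity.

All exponents of $q$ in $\bZ_c$ lie in $-\frac{c^2}4+\frac{K^2}{12}+\frac{g-1}6+\Z$. For the first term of \eqref{formula} this follows from \eqref{equiv}. For the sum of the other two it follows from \eqref{project}, which holds for every $c$. This gives the law for $\tau\mapsto\tau+1$. Evenness in $\zeta$ is clear.

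Finally, $\zeta\mapsto\tau-\zeta$ sends $u$ to $q^{-1/4}z^{1/2}\sigma u$ and $R$ to $qz^{-2}R$. Since $\Psi_a$ has degree $-D^2$ in $u$, this produces the stated scalar factor. It remains to check that replacing $u$ by $\sigma u$ shifts $c$ by $D$ in each term of \eqref{formula}. This follows from
\begin{gather*}
V_c(\sigma u,v)=V_{c+D}(u,v),\qquad V_c(\mathsf t^2u,v)=(-1)^{cD}V_c(u,v),\\
(\sigma u)^{(1)}=\mathsf t^2u^{(1)},\qquad(\sigma u)^{(i)}=i\,\mathsf t^2\sigma u^{(i)}.\qedhere
\end{gather*}
\end{proof}

\end{document}
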